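\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\Ld}{F_d^\infty}
\DeclareMathOperator{\Mult}{Mult}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\re}{Re}
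\DeclareMathOperator{\im}{Im}

\begin{document}

\title{A nonlinear Lebesgue decomposition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Lebesgue decomposition of Kennedy and Yang beyond the
complete Nevanlinna-Pick setting. On the multiplier algebra of any regular
unitarily invariant space, and in particular on $H^\infty(\bB_d)$, every
bounded linear functional is uniquely the sum of a weak-* continuous
functional and a singular one. The decomposition is nonlinear in general.
The optimal constant in the accompanying norm inequality is $1.888\ldots$,
and it drops to $1$ for complete Nevanlinna-Pick spaces. For the polydisk
$\bD^d$, the decomposition holds if and only if $d\leq2$. We also prove that
all of these multiplier algebras, including $H^\infty(\bB_d)$ and
$H^\infty(\bD^d)$ for every $d$, have strongly unique preduals.
\end{abstract}

\maketitle

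\section{Introduction}

This paper establishes a Lebesgue decomposition, with the best possible
constant, for functionals on a class of operator algebras that contains the
algebra $H^\infty(\bB_d)$ of bounded analytic functions on the unit ball of
$\bC^d$. A functional on a dual operator algebra is \emph{absolutely
continuous} if it is weak-* continuous. It is \emph{singular} if its norm is
attained in the limit along a weak-* null net in the unit ball.

Takesaki \cite{Tak58} showed that a functional $\phi$ on a von Neumann
algebra splits uniquely as $\phi_a+\phi_s$, with $\phi_a$ absolutely
continuous and $\phi_s$ singular, and that $\|\phi\|=\|\phi_a\|+\|\phi_s\|$.
The same holds for $H^\infty(\bD)$ by work of Ando \cite{And78}, and for
finite maximal subdiagonal algebras by work of Ueda \cite{Ued09}. Kennedy and
Yang \cite{KY14} obtained such a splitting, with
$\|\phi_a\|+\|\phi_s\|\leq\sqrt2\|\phi\|$, for the quotients of the
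noncommutative analytic Toeplitz algebra $\Ld$. These include the multiplier
algebras of irreducible complete Nevanlinna-Pick spaces
\cite{AM00,AP00,DP98}.

Without the Nevanlinna-Pick property, much less has been known. Davidson and
Hartz \cite{DH23}, extending \cite{CD16a}, decomposed the dual of the
\emph{norm closure of the polynomials} in the multiplier algebra of a regular
unitarily invariant space. This is a space on $\bB_d$, $d<\infty$, with kernel
\begin{equation}\label{eq:kernel}
\sum_{n\geq0}a_n\langle z,w\rangle^n,\qquad a_0=1,\quad a_n>0,\quad
\lim_n a_n/a_{n+1}=1.
\end{equation}
For the full algebra there is an obstruction. Clou\^atre and Hartz \cite{CH22}
showed that for $d\geq2$, neither $H^\infty(\bB_d)$ nor $H^\infty(\bD^d)$
inherits a decomposition from $L^\infty$ of the distinguished boundary.

All of the decompositions above are linear. Our main result shows that the
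theorem of Kennedy and Yang holds far more widely once linearity is given up.
Let $\tau$ be the number in $(0,1)$ for which the circular segment
$\{z:|z|\leq1,\ \re z\geq\tau\}$ has logarithmic capacity $\tau$, and put
\[
\kappa=1/\tau=1.888\ldots.
\]

\begin{thm}[Lebesgue decomposition]\label{thm:main}
Let $\cA$ be one of the following algebras:
\begin{enumerate}
\item a quotient of $\Ld$ by a weak-* closed two-sided ideal,
\item the multiplier algebra of a regular unitarily invariant space, or
\item $H^\infty(\Omega)$, where $\Omega$ is the bidisk or a bounded strictly
pseudoconvex domain in $\bC^d$ with smooth boundary.
\end{enumerate}
Then every $\phi\in\cA^*$ can be written in exactly one way as
$\phi=\phi_a+\phi_s$, with $\phi_a$ absolutely continuous and $\phi_s$
singular. Moreover,
\[
\|\phi\|\leq\|\phi_a\|+\|\phi_s\|\leq\kappa\|\phi\|.
\]
\end{thm}

All three cases come from a single criterion, Theorem \ref{thm:abstract}.
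Write $\kappa(\cA)$ for the least constant that can replace $\kappa$ for a
given algebra $\cA$.

\begin{thm}[Optimal constants]\label{thm:constants}
\leavevmode
\begin{enumerate}
\item If $\cA$ is a quotient of $\Ld$, then $\kappa(\cA)$ is either $1$ or
$\sqrt2$. It is $1$ if $\cA$ is commutative, and hence for the multiplier
algebra of every irreducible complete Nevanlinna-Pick space.
\item Let $\cA$ be $H^\infty(\bD^2)$, or the multiplier algebra of a space
\eqref{eq:kernel} with $d\geq2$ and $(a_n)$ nondecreasing and unbounded. Then
$\kappa(\cA)=\kappa$, and the map $\phi\mapsto\phi_a$ is not linear.
\end{enumerate}
\end{thm}

This determines the constant along the whole standard scale of spaces on the
ball, with a jump at the Drury-Arveson space.

\begin{cor}\label{cor:scale}
Let $d\geq2$ and $s>0$, and let $\cH_s$ be the space on $\bB_d$ with kernel
$(1-\langle z,w\rangle)^{-s}$. Then
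\[
\kappa(\Mult(\cH_s))=\begin{cases}1&\text{if }s\leq1,\\ \kappa&\text{if }s>1.\end{cases}
\]
In particular, $\kappa(H^\infty(\bB_d))=\kappa$.
\end{cor}

It is natural to hope that Theorem \ref{thm:main} holds for all multiplier
algebras, or at least for all polydisks and all unitarily invariant spaces. It
does not.

\begin{thm}\label{thm:failure}
The uniqueness assertion of Theorem \ref{thm:main} fails for $H^\infty(\bD^d)$
whenever $d\geq3$. For every $d\geq2$, it also fails for the multiplier
algebra of some unitarily invariant space on $\bB_d$ with
$1/C\leq a_n/a_{n+1}\leq C$ for a constant $C$.
\end{thm}

Ando, Ueda, and Kennedy and Yang all deduced from their decompositions that
the predual is unique. For $d\geq2$, the corresponding question is recorded as
open for $H^\infty(\bB_d)$ in \cite{KY14,CD16b}, and for the polydisk in
\cite{GHT23}. We answer both questions by combining the structure behind
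Theorem \ref{thm:main} with an automatic continuity theorem of Blecher and
Magajna \cite{BM05}.

\begin{thm}\label{thm:predual}
The multiplier algebra of every regular unitarily invariant space has a
strongly unique predual. So does $H^\infty(\Omega)$, if $\Omega$ is a ball, a
polydisk, a bounded planar domain, or a bounded strictly pseudoconvex domain
with smooth boundary.
\end{thm}

Section 2 collects background material, and Section 3 contains the general
criterion. We verify it for quotients of $\Ld$ in Section 4, and for the
remaining algebras in Section 5. Section 6 shows that the constant is optimal
and gives the counterexamples. Preduals are treated in Section 7.

\section{Preliminaries}

\subsection{The bidual}\label{sub:bidual}

We use \cite{BL04} as a reference for operator algebras. Let $\cA$ be a unital
dual operator algebra with predual $\cA_*\subseteq\cA^*$, and regard $\cA$ as
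a unital subalgebra of a $\mathrm{C}^*$-algebra $\cB$. Then $\cA^{**}$ is a
weak-* closed subalgebra of the von Neumann algebra $\cB^{**}$, and adjoints
will be taken in $\cB^{**}$. Functionals on $\cA$ are identified with their
weak-* continuous extensions to $\cA^{**}$.

Restriction to $\cA_*$ is a contractive homomorphism $q:\cA^{**}\to\cA$ that
fixes $\cA$. Its kernel
\[
K=K(\cA)=(\cA_*)^\perp
\]
is a weak-* closed ideal, and a functional is absolutely continuous if and
only if it vanishes on $K$. If $T:\cA\to\cA'$ is linear and weak-* continuous,
then $qT^{**}=Tq$, so $T^{**}K(\cA)\subseteq K(\cA')$.

By Goldstine's theorem, the unit ball of $K$ consists of the cluster points of
the weak-* null nets in the unit ball of $\cA$. Hence $\phi$ is singular if
and only if
\[
\|\phi\|=\|\phi|_K\|=\dist(\phi,\cA_*).
\]
Thus $\phi_a$, when it exists, is a nearest point to $\phi$ in $\cA_*$.

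\begin{rem}
Suppose $(J_k)$ is a decreasing sequence of weak-* closed ideals of finite
codimension with zero intersection. Then $\bigcup_kJ_k^\perp$ is dense in
$\cA_*$, so $\phi$ is singular if and only if $\|\phi|_{J_k}\|=\|\phi\|$ for
all $k$. Taking $J_k$ to be the functions vanishing to order $k$ at the origin
recovers the definition in \cite{KY14}. An arbitrary quotient of $\Ld$ need
not carry such a sequence, which is why we use the intrinsic definition. It is
the description of singularity in \cite[Proposition 2.2]{CH22}.
\end{rem}

\subsection{Unitarily invariant spaces}\label{sub:spaces}

Let $\cH$ have kernel \eqref{eq:kernel}, and let
$\cM=\Mult(\cH)\subseteq B(\cH)$. The following facts can be found in
\cite[Section 2]{DH23}. The monomials are orthogonal, with
$\|z^\alpha\|_\cH^2=\alpha!/(|\alpha|!\,a_{|\alpha|})$. The norm of $\cM$ is
unitarily invariant and dominates the supremum norm. On bounded sets, weak-*
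convergence is pointwise convergence. The polynomials are multipliers, and by
taking Fej\'er means, those in the unit ball of $\cM$ are weak-* dense in it.

By \cite[Theorem 4.6]{GHX04}, the $\mathrm{C}^*$-algebra $\cT$ generated by
$M_{z_1},\ldots,M_{z_d}$ contains the compact operators. The quotient is
$C(S)$, where $S$ is the unit sphere, and $M_{z_i}$ has symbol $z_i$.

For $\cM$ we take $\cB=B(\cH)$. The algebra $\cB^{**}$ is the direct sum of
$B(\cH)$ and the bidual of the Calkin algebra, and on $\cM^{**}$ the first
coordinate is $q$. So $K$ lies in the second summand. Consequently, for
$G\in K$, $f\in\cM$ and a compact operator $Y$,
\begin{equation}\label{eq:calkin}
YG=0,\qquad \|f+G\|\leq\max\{\|f\|,\ \|f\|_e+\|G\|\},
\end{equation}
where $\|f\|_e$ is the essential norm of $M_f$.

We write $f_{[n]}$ for the homogeneous part of degree $n$ of an analytic
function $f$.

\subsection{The constant}

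For $0\leq t<1$, let $L_t=\{z:|z|\leq1,\ \re z\geq t\}$. If $t=\cos\theta$,
then the map $(z-e^{i\theta})/(z-e^{-i\theta})$ takes the exterior of $L_t$
onto a sector of opening $2\pi-\theta$. Straightening this sector gives
\[
\capa L_t=\frac{\pi\sin\theta}{(2\pi-\theta)\sin\bigl(\pi^2/(2\pi-\theta)\bigr)}.
\]
The capacity decreases continuously to $0$ as $t\to1$, so $\capa L_\tau=\tau$
for exactly one $\tau$. Numerically, $\theta\approx1.0127$ and
$\tau\approx0.5296$. Let $A(\bD)$ denote the disk algebra.

\begin{lem}\label{lem:capacity}
The maximum of $|u(0)|$, over all $u\in A(\bD)$ such that
$\bar wu(w)\in L_\tau$ for every $w\in\bT$, is equal to $\tau$. It is attained
by a function with $u(0)=\tau$.
\end{lem}

\begin{proof}
Let $v$ map $\bD$ conformally onto the exterior of $L_\tau$, with
$v(w)=\tau/w+O(1)$ near $0$. It extends continuously to $\bT$, and
$u(w)=wv(w)$ is the required function.

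For the upper bound, let $\gamma$ be the Green function of the exterior of
$L_\tau$ with pole at infinity, extended by zero. If $u$ is as in the
statement and $u(0)\neq0$, then $\gamma(u(w)/w)+\log|w|$ extends to a
continuous subharmonic function on the disk. It vanishes on $\bT$, and its
value at $0$ is $\log(|u(0)|/\tau)$. The maximum principle gives
$|u(0)|\leq\tau$.
\end{proof}

\section{The Lebesgue decomposition}

The linear decompositions described in the introduction are implemented by
projections in the bidual. The following weaker condition takes their place.

\begin{defn}
With $\cA\subseteq\cB$ as in Section \ref{sub:bidual}, let
\[
\Delta=\{X\in\cA^{**}:\|X\|\leq1,\ KX^*K\subseteq K\}.
\]
We say that $\cA$ is \emph{admissible} if, for some choice of $\cB$,
\[
\|\psi\|=\sup_{X\in\Delta}\re\psi(X),\quad\forall\psi\in\cA_*.
\]
\end{defn}

Since $\Delta$ is invariant under multiplication by unimodular scalars, it
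suffices that $q(\Delta)$ be weak-* dense in the unit ball of $\cA$.

\begin{lem}\label{lem:gamma}
Let $X\in\Delta$, and let $G$ be in the unit ball of $K$. There is a linear
contraction $\Gamma:A(\bD)\to\cA^{**}$ such that
\[
\Gamma(1)=X,\qquad\Gamma(w^{n+1})=(GX^*)^nG,\quad n\geq0.
\]
It satisfies $\Gamma(u)-u(0)X\in K$ for every $u\in A(\bD)$.
\end{lem}

\begin{proof}
Represent $\cB^{**}$ on a Hilbert space, and let $U$ be a unitary dilation of
the contraction
\[
T=\begin{pmatrix}0&G\\X^*&0\end{pmatrix}.
\]
For a polynomial $u=\sum u_nw^n$, the compression of $U^{-1}u(U^2)$ is
$u_0T^*+\sum_{n\geq1}u_nT^{2n-1}$. The upper right entry of this operator is
$\Gamma(u)$, so $\|\Gamma(u)\|\leq\|u\|_\infty$. Since $KX^*K\subseteq K$,
induction shows that $(GX^*)^nG\in K$ for all $n\geq0$.
\end{proof}

\begin{thm}\label{thm:abstract}
Let $\cA$ be admissible. Then every $\phi\in\cA^*$ is uniquely the sum of an
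absolutely continuous functional $\phi_a$ and a singular functional $\phi_s$,
and $\|\phi_a\|+\|\phi_s\|\leq\kappa\|\phi\|$.
\end{thm}

\begin{proof}
Let $\delta=\|\phi|_K\|$, and choose $G$ in the unit ball of $K$ with
$\phi(G)=\delta$. Every $\rho\in\phi+\cA_*$ agrees with $\phi$ on $K$, and is
singular precisely when $\|\rho\|=\delta$. The infimum of $\|\rho\|$ over this
coset is $\delta$.

Fix $X\in\Delta$ and $\rho\in\phi+\cA_*$. By Lemma \ref{lem:gamma} and the
Hahn-Banach theorem, there is a measure $\mu$ on $\bT$ with
$\|\mu\|\leq\|\rho\|$ and
\begin{equation}\label{eq:measure}
\rho(\Gamma(u))=\int\bar wu(w)\,d\mu(w),\quad\forall u\in A(\bD).
\end{equation}
Taking $u=1$, $w$ and $w^2$ gives
\[
\int\bar w\,d\mu=\rho(X),\qquad\mu(\bT)=\delta,\qquad\int w\,d\mu=\phi(GX^*G).
\]
By Minkowski's inequality, $\|\re\mu\|^2+\|\im\mu\|^2\leq\|\mu\|^2$. Since
$\|\re\mu\|\geq\delta$, we obtain
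\[
\Bigl|\rho(X)-\overline{\phi(GX^*G)}\Bigr|
=\Bigl|\int\bar w\,d(\mu-\bar\mu)\Bigr|\leq2\sqrt{\|\rho\|^2-\delta^2}.
\]
The term $\phi(GX^*G)$ does not depend on $\rho$. If
$\rho_1,\rho_2\in\phi+\cA_*$, then $\rho_1-\rho_2\in\cA_*$, and taking the
supremum over $X\in\Delta$ yields
\[
\|\rho_1-\rho_2\|\leq2\sqrt{\|\rho_1\|^2-\delta^2}+2\sqrt{\|\rho_2\|^2-\delta^2}.
\]
Hence every norm-minimizing sequence in $\phi+\cA_*$ is Cauchy, and the coset
contains exactly one functional $\phi_s$ of norm $\delta$. Setting
$\phi_a=\phi-\phi_s$ proves existence and uniqueness.

Now take $\rho=\phi_s$ in \eqref{eq:measure}. Then
$\|\mu\|\leq\delta=\mu(\bT)$, so $\mu$ is positive. Let $u$ be the extremal
function from Lemma \ref{lem:capacity}. We have $\|u\|_\infty\leq1$, and
$\phi_a(\Gamma(u))=\tau\phi_a(X)$ because $\phi_a$ vanishes on $K$. Therefore
\[
\|\phi\|\geq\re\phi(\Gamma(u))=\tau\re\phi_a(X)+\int\re(\bar wu)\,d\mu
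\geq\tau\re\phi_a(X)+\tau\|\phi_s\|.
\]
Taking the supremum over $X\in\Delta$ completes the proof.
\end{proof}

\section{Quotient algebras}

In this section $d$ may be any nonzero cardinal. Let $F_d^2$ be the Hilbert
space of square summable power series in $d$ noncommuting variables, with
orthonormal basis of monomials $Z_v$. The algebra $\Ld$ consists of the
bounded left multiplication operators on $F_d^2$. We write $y(0)$ for the
constant term of a series $y$.

For finite $d$, the projection in Proposition \ref{prop:projection} below is
the universal structure projection of \cite{KY14}. We give a direct
construction that does not depend on $d$. It rests on the following instance
of the wandering vector argument behind Popescu's inner-outer factorization
\cite{Pop95}.

\begin{lem}\label{lem:outer}
For $A\in\Ld$ and $t>0$, there is $C\in\Ld$ with $\|C\|\leq1$,
$\|AC\|\leq1/t$ and $C(0)\geq(1+t^2\|A1\|^2)^{-1/2}$.
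\end{lem}

\begin{proof}
Define $T:F_d^2\to F_d^2\oplus F_d^2$ by $Tx=(x,tAx)$. This operator is
bounded below and commutes with right multiplication by monomials. Choose $y$
with $y(0)>0$ such that $Ty$ is a unit vector orthogonal to
$\{Tx:x(0)=0\}$.

Right multiplications by the variables are isometries with orthogonal ranges,
so the vectors $T(yZ_v)$ are orthonormal. Hence
$\|yx\|^2+t^2\|Ayx\|^2=\|x\|^2$ for every polynomial $x$. Left multiplication
by $y$ is therefore a contraction $C$ with $\|AC\|\leq1/t$. Finally,
$1=\langle Ty,y(0)T1\rangle\leq y(0)\|T1\|$.
\end{proof}

\begin{prop}\label{prop:projection}
Let $\cA$ be a quotient of $\Ld$ by a weak-* closed two-sided ideal. Then
$K=\cA^{**}p$ for a projection $p\in\cA^{**}$.
\end{prop}

\begin{proof}
Suppose first that $\cA=\Ld$, and take $\cB=B(F_d^2)$. The set
\[
\Sigma=\{C\in\cA^{**}:\|C\|\leq1,\ q(C)=1\}
\]
is weak-* compact and closed under multiplication. We claim that for each
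$G\in K$ there is $C\in\Sigma$ with $GC=0$.

By Goldstine's theorem and convexity, some bounded net $(A_\lambda)$ in $\cA$
converges to $G$ in the $\sigma$-strong-* topology of $\cB^{**}$. The
canonical normal homomorphism $\cB^{**}\to\cB$ sends $G$ to $q(G)=0$, so
$\|A_\lambda1\|\to0$. Fix $t>0$, let $C_\lambda$ be given by Lemma
\ref{lem:outer} for $A_\lambda$, and let $C_t$ be a weak-* cluster point of
$(C_\lambda)$ in $\cA^{**}$. Since $A_\lambda^*\to G^*$ strongly, we have
$\|GC_t\|\leq1/t$. Also, $q(C_t)$ is a contraction with constant term $1$, so
it equals $1$. Any cluster point of $C_t$ as $t\to\infty$ proves the claim.

Suppose $C,C'\in\Sigma$ satisfy $G_1C=\cdots=G_{n-1}C=0$ and $(G_nC)C'=0$.
Then $G_jCC'=0$ for all $j\leq n$. By induction and compactness, there is
$e\in\Sigma$ with $Ke=0$. Since $1-e\in K$, the contraction $e$ is idempotent,
so it is a projection. Thus $K=\cA^{**}p$ with $p=1-e$.

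In general, let $Q:\Ld\to\cA$ be the quotient map. Then $Q^{**}$ is a
contractive surjective homomorphism, and it maps $K(\Ld)$ into $K(\cA)$. This
last map is onto: if $Q^{**}X\in K(\cA)$, then $Q(qX)=0$, so
$Q^{**}X=Q^{**}(X-qX)$. Hence $Q^{**}(p)$ is the required projection.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main}(1) and \ref{thm:constants}(1)]
Let $e=1-p$. If $A$ is in the unit ball of $\cA$, then $q(Ae)=A$ and
$K(Ae)^*=KeA^*=0$. So $\cA$ is admissible, and Theorem \ref{thm:abstract}
applies.

The functional $\phi(\,\cdot\,e)$ vanishes on $K$, and $\phi(\,\cdot\,p)$
attains its norm on $K$. These are therefore $\phi_a$ and $\phi_s$, and
\[
\kappa(\cA)=\sup\{\|Xe+Yp\|:X,Y\in\cA^{**},\ \|X\|,\|Y\|\leq1\}.
\]
Since $\|Xe+Yp\|^2=\|XeX^*+YpY^*\|$, this is at most $\sqrt2$. If $p$ is
central, then it equals $1$. This is the case when $\cA$ is commutative, for
then so is $\cA^{**}$.

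Suppose $p$ is not central. Since $p\cA^{**}e\subseteq Ke=0$, there is $Y=eYp$
of norm one. Then $\|e+Y\|^2=\|e+YY^*\|=2$, so $\kappa(\cA)=\sqrt2$.
\end{proof}

\section{Multiplier algebras}

\subsection{Regular unitarily invariant spaces}

Let $\cH$ and $\cM$ be as in Section \ref{sub:spaces}. We will show that $K$
is invariant under the adjoints of the coordinate multipliers. This is an
analogue for $\cM$ of the tightness of the ball algebra, in the sense of Cole
and Gamelin \cite{CG82}. Throughout, $C$ denotes a constant depending only on
$\cH$.

Fix $1\leq i\leq d$. For $f$ homogeneous of degree $n$, define
\[
Nf=nf,\qquad Rf=(n+d-1)f,\qquad Bf=\frac{\partial_if}{n+d-1},
\]
with $B1=0$. Then $BR=\partial_i$. If $P$ is the Szeg\H{o} projection on
$L^2(S,\sigma)$, where $\sigma$ is normalized surface measure, then
$Bf=P(\bar z_if)$ for every polynomial $f$. In degree $n\geq1$ we have
\[
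M_{z_i}^*f=\frac{a_{n-1}}{na_n}\,\partial_if.
\]
So by regularity, $B$ is bounded on $\cH$ and $B-M_{z_i}^*$ is compact. For a
polynomial $g$, put
\[
D(g)=BM_g-M_{Bg}\in B(\cH).
\]

\begin{lem}\label{lem:hankel}
If $g$ is a polynomial of degree at most $n$ with $g(0)=0$, then
\[
\|D(Rg)\|\leq Cn^{d/(d+1)}\|g\|_\cM.
\]
\end{lem}

\begin{proof}
Assume that $\|g\|_\cM=1$, and fix an integer $1\leq m\leq n$. For a
polynomial $f$ we have $(Rg)f=R(gf)-gNf$, and hence
\[
D(Rg)f=B((Rg)f)-(\partial_ig)f=g\,\partial_if-B(gNf).
\]
Since $\partial_if=BRf$, it follows that
\begin{equation}\label{eq:low}
\|D(Rg)f\|_\cH\leq Cm\|f\|_\cH\quad\text{if }\deg f<m.
\end{equation}

For higher degrees we use a different formula:
\[
D(Rg)f=P(hf),\qquad h=\bar z_iRg-\partial_ig\ \text{ on }S.
\]
For a function $f$ and a point $\zeta$, write
$f_\zeta(\lambda)=f(\lambda\zeta)$. Let $b_\ell=\binom{\ell+d-1}{d-1}$, and
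let $\cE$ and $\cF$ be the spaces on $\bD$ in which the monomials are
orthogonal, with
\[
\|\lambda^\ell\|_\cE^2=1/a_\ell,\qquad\|\lambda^\ell\|_\cF^2=b_\ell/a_\ell.
\]

We first estimate the slices of $h$ as multipliers of $\cE$. For $\zeta\in S$,
the space $\cE$ is the restriction of $\cH$ to the disk $\bD\zeta$, so
$\|g_\zeta\|_{\Mult(\cE)}\leq1$. The map $\xi\mapsto g_\xi$ is a
$\Mult(\cE)$-valued polynomial of degree at most $n$. By the maximum
principle, $\|g_\xi\|_{\Mult(\cE)}\leq|\xi|^n$ whenever $|\xi|\geq1$.

Let $e_i$ be the $i$-th standard basis vector, and let
$\eta=e_i-\bar\zeta_i\zeta$. Then $\eta\perp\zeta$ and $|\eta|\leq1$. By
Euler's identity, for $|\lambda|=1$,
\[
\lambda h_\zeta(\lambda)=(d-1)\bar\zeta_i\,g_\zeta(\lambda)
-\frac{d}{dt}\Big|_{t=0}g_{\zeta+t\eta}(\lambda).
\]
In particular, $h_\zeta$ is an analytic polynomial of degree less than $n$. On
the circle $|t|=n^{-1/2}$ we have $1\leq|\zeta+t\eta|^n\leq(1+1/n)^{n/2}<2$.
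By Cauchy's estimate, the derivative above has norm at most $2\sqrt n$ in
$\Mult(\cE)$. Multiplication by $\lambda$ is bounded below on $\cE$, so
\begin{equation}\label{eq:slice}
\|h_\zeta\|_{\Mult(\cE)}\leq C\sqrt n.
\end{equation}

Next we pass from $\cE$ to $\cF$. Let $F$ be a polynomial in $\lambda$ with no
terms of degree less than $m$. Put $\ell_j=m+jn$, and write
$F=\sum_{j\geq0}F_j$, where $F_j$ has degrees in $[\ell_j,\ell_j+n)$. Then
$h_\zeta F_j$ has degrees in $[\ell_j,\ell_j+2n)$, and each integer lies in at
most two of these intervals. The sequence $(b_\ell)$ is nondecreasing, and
$b_{\ell+2n}\leq(3n/m)^{d-1}b_\ell$ for $\ell\geq m$. Thus \eqref{eq:slice}
gives
\[
\|h_\zeta F\|_\cF^2\leq2\sum_jb_{\ell_j+2n}\|h_\zeta F_j\|_\cE^2
\leq Cn(n/m)^{d-1}\|F\|_\cF^2.
\]

A homogeneous polynomial $f$ of degree $\ell$ satisfies
$\|f\|_\cH^2=(b_\ell/a_\ell)\int_S|f|^2\,d\sigma$. Hence
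$\|f\|_\cH^2=\int_S\|f_\zeta\|_\cF^2\,d\sigma(\zeta)$ for all polynomials $f$.
The projection $P$ is contractive on each eigenspace of the circle action on
$L^2(S,\sigma)$. So if $f$ has no terms of degree less than $m$, then
\begin{equation}\label{eq:high}
\|P(hf)\|_\cH^2\leq\int_S\|h_\zeta f_\zeta\|_\cF^2\,d\sigma(\zeta)
\leq Cn(n/m)^{d-1}\|f\|_\cH^2.
\end{equation}
Combining \eqref{eq:low} and \eqref{eq:high} with
$m=\lceil n^{d/(d+1)}\rceil$ proves the lemma.
\end{proof}

\begin{prop}\label{prop:tight}
We have $M_{z_i}^*K\subseteq K$ for each $i$, and $\cM$ is admissible.
\end{prop}

\begin{proof}
Let $W_0(w)=1+w$. For $k\geq1$, let $W_k$ be the polynomial whose coefficient
sequence vanishes outside $(2^{k-1},2^{k+1})$, equals $1$ at $2^k$, and is
linear on either side of $2^k$. These de la Vall\'ee Poussin kernels are
bounded in $L^1(\bT)$, and $\sum_k\widehat W_k(n)=1$ for $n\geq0$. By rotation
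invariance, the operators
\[
V_kg=\sum_n\widehat W_k(n)g_{[n]}
\]
are uniformly bounded on $\cM$.

Let $k\geq1$. The Schwarz lemma, applied to the $\cM$-valued polynomial
$t\mapsto(V_kg)(t\,\cdot)$, gives
$\|(V_kg)(t\,\cdot)\|_\cM\leq Ct^{2^{k-1}}\|g\|_\cM$ for $0\leq t\leq1$. Hence
\[
\|R^{-1}V_kg\|_\cM=\Bigl\|\int_0^1t^{d-2}(V_kg)(t\,\cdot)\,dt\Bigr\|_\cM
\leq C2^{-k}\|g\|_\cM.
\]
By Lemma \ref{lem:hankel}, $\|D(V_kg)\|\leq C2^{-k/(d+1)}\|g\|_\cM$. So the
series $\sum_kDV_k$ converges in norm to an operator
$\widetilde D:\cM\to B(\cH)$. Each $V_k$ is weak-* continuous and of finite
rank, so $\widetilde D^{**}$ vanishes on $K$.

Let $g\in\cM$. Since $\sum_kV_kg$ converges to $g$ in $\cH$, we have
$\widetilde D(g)f=B(gf)-(Bg)f$ for every polynomial $f$. It follows that
$\beta(g)=Bg$ is a multiplier, and that
\[
BM_g=M_{\beta(g)}+\widetilde D(g).
\]
The map $\beta:\cM\to\cM$ is bounded, and it is weak-* continuous because it
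acts on one Taylor coefficient at a time. Passing to biduals and using
\eqref{eq:calkin}, we obtain
\[
M_{z_i}^*G=BG=\beta^{**}(G)\in K,\quad\forall G\in K.
\]
Hence $M_f^*K\subseteq K$ for every polynomial $f$. So $\Delta$ contains the
polynomials in the unit ball of $\cM$, and these are weak-* dense in it.
\end{proof}

\subsection{Bounded analytic functions}

Let $\Omega$ be a bounded strictly pseudoconvex domain with smooth boundary.
We use two published results. By Kerzman \cite{Ker71}, every bounded smooth
$\bar\partial$-closed $(0,1)$-form $\omega$ on $\Omega$ is of the form
$\bar\partial u$, where the H\"older norm of $u$ of order $1/4$ is at most
$C_\Omega\|\omega\|_\infty$. By Cole and Range \cite{CR72}, every function in
the unit ball of $H^\infty(\Omega)$ is a pointwise limit of a sequence in the
unit ball of $A(\Omega)=H^\infty(\Omega)\cap C(\overline\Omega)$.

\begin{prop}\label{prop:spc}
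Let $\cA=H^\infty(\Omega)$ and $\cB=L^\infty(\Omega)$. Then
$C(\overline\Omega)K\subseteq K$, and $\cA$ is admissible.
\end{prop}

\begin{proof}
Let $G\in K$ be the weak-* limit of a bounded net $(g_\lambda)$ in $\cA$. Then
$g_\lambda\to0$ uniformly on compact sets. Solve
$\bar\partial u_\lambda=g_\lambda\,d\bar z_i$ with uniform H\"older bounds.
After passing to a subnet, $u_\lambda$ converges uniformly to a function $u$,
which is necessarily analytic.

The functions $\bar z_ig_\lambda-u_\lambda+u$ form a bounded net in $\cA$. It
tends to $0$ pointwise, and to $\bar z_iG$ in $\cB^{**}$. So
$\bar z_iG\in K$. The Stone-Weierstrass theorem now gives
$C(\overline\Omega)K\subseteq K$. Hence $\Delta$ contains the unit ball of
$A(\Omega)$, and $\cA$ is admissible.
\end{proof}

For the bidisk, we first remove the part of $K$ that comes from functions of
one variable.

\begin{prop}\label{prop:bidisk}
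The algebra $H^\infty(\bD^2)$ is admissible.
\end{prop}

\begin{proof}
Take $\cB=L^\infty(\bT^2)$. Let $p$ be the projection from Proposition
\ref{prop:projection} for $F_1^\infty=H^\infty(\bD)$. For $j=1,2$, let
$\iota_j:H^\infty(\bD)\to H^\infty(\bD^2)$ be the embedding $f\mapsto f(z_j)$.
Then $p_j=\iota_j^{**}(p)$ is a projection in $K$. Put $e=(1-p_1)(1-p_2)$.

Every $g\in H^\infty(\bD^2)$ can be written as $g=z_1g'+\iota_2(g'')$, where
$g''=g(0,\cdot)$, and the maps $g\mapsto g'$ and $g\mapsto g''$ are weak-*
continuous. Hence every $G\in K$ has the form
\[
G=z_1G'+\iota_2^{**}(G''),\qquad G'\in K,\quad G''\in K(H^\infty(\bD)).
\]
Since $G''=G''p$, multiplication by $e$ kills the second term, and
$\bar z_1eG=eG'$. Thus $eK$ is invariant under $\bar z_1$, and by symmetry
under $\bar z_2$. If $f$ is a polynomial in the unit ball, it follows that
$ef\in\Delta$, and $q(ef)=f$. These polynomials are weak-* dense in the unit
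ball.
\end{proof}

Parts (2) and (3) of Theorem \ref{thm:main} now follow from Theorem
\ref{thm:abstract} and Propositions \ref{prop:tight}, \ref{prop:spc} and
\ref{prop:bidisk}.

\section{Optimality}

Let $d\geq2$, and put $\zeta_k=2^{-1/2}(1,e^{i/k},0,\ldots,0)\in S$. For each
$k$, the number $r_k=\sup_{l\neq k}|\langle\zeta_k,\zeta_l\rangle|$ is less
than $1$.

\begin{lem}\label{lem:peaks}
Let $\cH$ be a regular unitarily invariant space with $(a_n)$ nondecreasing
and unbounded. There are integers $n_1<n_2<\cdots$, each of them twice a
prime, such that the functions
\[
h_j(z)=\sum_{k\geq j}\langle z,\zeta_k\rangle^{n_k}
\]
satisfy $\|h_j\|_\cM\leq1+2^{2-j}$.
\end{lem}

\begin{proof}
Let $\zeta\in S$, and let $T$ be multiplication by $\langle z,\zeta\rangle$.
We claim that for every polynomial $f$,
\begin{equation}\label{eq:peak}
\limsup_n\|M_f+T^n\|\leq\max\Bigl\{\|M_f\|,\ 1+\max_{\bT\zeta}|f|\Bigr\}.
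\end{equation}
We may take $\zeta=e_1$. The formula for the norms of monomials shows that
$\|T\|\leq1$ and $\|T^nz^\alpha\|_\cH^2\leq1/a_{n+|\alpha|}$. So $T^n\to0$
strongly. Also $T^{*n}\to0$ strongly, because $T^*$ lowers degrees. Hence
$\|YT^n\|\to0$ and $\|T^nY\|\to0$ for compact $Y$.

Let $J$ be the ideal of operators in $\cT$ whose symbols vanish on $\bT\zeta$.
For $Y\in J$ and every $m$, the previous observation gives
$\limsup_n\|YT^n\|\leq\|YT^m\|_e$, and the right side tends to $0$ as
$m\to\infty$. So $\|YT^n\|\to0$, and similarly $\|T^nY\|\to0$.

Represent $\ell^\infty(\cT)/c_0(\cT)$ faithfully on a Hilbert space $H$, and
let $t$ be the class of $(T^n)$. Then $Jt=tJ=0$. The subspace $\overline{JH}$
reduces $\cT$ and $t$, and $t$ vanishes on it. On the orthogonal complement,
the action of $\cT$ factors through $\cT/J=C(\bT\zeta)$. This proves
\eqref{eq:peak}.

Write $f_{j,k}=\sum_{l=j}^k\langle z,\zeta_l\rangle^{n_l}$. We choose $n_k$
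inductively, so large that $r_k^{n_k}\leq2^{-k}$ and
\[
\|f_{j,k}\|_\cM\leq\max\{\|f_{j,k-1}\|_\cM,\ 1+2^{1-j}\}+2^{-k},\quad\forall j<k.
\]
This is possible by \eqref{eq:peak}, since $|f_{j,k-1}|\leq2^{1-j}$ on
$\bT\zeta_k$. Then $\|f_{j,k}\|_\cM\leq1+2^{2-j}$ for all $k\geq j$, and we
let $k\to\infty$.
\end{proof}

The lemma applies to the Hardy space of the ball, whose multiplier algebra is
$H^\infty(\bB_d)$. We can transfer it from $\bB_2$ to the polydisk $\bD^d$ by
replacing $h_j$ with $h_j(z_1/\sqrt2,z_2/\sqrt2)$ and $\zeta_k$ with
$\sqrt2\zeta_k$. We keep the same notation in that case.

Let $\cA$ be $H^\infty(\bD^d)$ or an algebra $\cM$ as in the lemma. The
sequence $(h_j)$ is weak-* null in $\cA$, and $\limsup_j\|h_j\|\leq1$. Define
$U_k:\cA\to A(\bD)$ by
\[
(U_kf)(w)=\sum_{l\geq0}f_{[ln_k]}(\zeta_k)(1-1/k)^lw^l.
\]
Averaging the slice $f_{\zeta_k}$ over the $n_k$-th roots of unity shows that
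$\|U_k\|\leq1$. No $n_k$ divides another, so $U_kh_j=(1-1/k)w$ for $k\geq j$.

Fix a free ultrafilter $\mathcal U$ on $\mathbb N$. For
$\Lambda\in A(\bD)^*$, define $\Lambda^\sharp\in\cA^*$ by
\[
\Lambda^\sharp(f)=\lim_{k\to\mathcal U}\Lambda(U_kf).
\]
Then $\|\Lambda^\sharp\|\leq\|\Lambda\|$. If $\delta_0$ denotes evaluation at
the origin, then $\delta_0^\sharp=\delta_0$. For a measure $\mu$ on $\bT$, let
$\Lambda_\mu(u)=\int\bar wu\,d\mu$. When $\mu$ is a probability measure,
$\Lambda_\mu^\sharp(h_j)=1$ for every $j$. In that case $\Lambda_\mu^\sharp$
is singular and has norm one.

\begin{proof}[Proof of Theorem \ref{thm:constants}(2)]
Consider the weak-* compact convex set
\[
\mathcal C=\{s\delta_0+(1-s)\Lambda_\mu:0\leq s\leq1,\ \mu\text{ a probability measure}\}
\subseteq A(\bD)^*.
\]
We claim that it contains a functional of norm at most $\tau$. If not, the
Hahn-Banach theorem provides $u\in A(\bD)$ with $\|u\|_\infty=1$ and
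$\re\Lambda(u)>\tau$ for all $\Lambda\in\mathcal C$. Testing against point
masses shows that $\bar wu(w)\in L_\tau$ on $\bT$, and testing against
$\delta_0$ shows that $\re u(0)>\tau$. This contradicts Lemma
\ref{lem:capacity}.

Let $\Lambda=s\delta_0+(1-s)\Lambda_\mu$ be such a functional, and let
$\phi=\Lambda^\sharp$. By uniqueness, $\phi_a=s\delta_0$ and
$\phi_s=(1-s)\Lambda_\mu^\sharp$. Hence
\[
\|\phi_a\|+\|\phi_s\|=1\geq\kappa\|\phi\|,
\]
so $\kappa(\cA)=\kappa$.

Let $m$ be normalized Lebesgue measure on $\bT$. Then
$\Lambda_{w\,dm}=\delta_0$, and $w\,dm$ is a linear combination of probability
measures. So $\delta_0\in\cA_*$ is a linear combination of singular
functionals, and $\phi\mapsto\phi_a$ cannot be linear.
\end{proof}

Corollary \ref{cor:scale} follows. Indeed, $\cH_s$ is a complete
Nevanlinna-Pick space for $s\leq1$, while for $s>1$ the coefficients
$a_n=\binom{n+s-1}{n}$ increase to infinity.

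The next two examples prove Theorem \ref{thm:failure}. Both use the singular
functional
\[
\chi(f)=\Lambda_m^\sharp(f)=\lim_{k\to\mathcal U}f_{[n_k]}(\zeta_k).
\]
In each case we find a nonzero $\psi\in\cA_*$ with $\|\chi+\psi\|\leq1$. Since
$(\chi+\psi)(h_j)\to1$, the functional $\chi+\psi$ is then singular as well.
It therefore has two different decompositions, with absolutely continuous
parts $0$ and $\psi$.

\begin{example}
Let $\cA=H^\infty(\bD^d)$ with $d\geq3$. For $f\in\cA$, the function
$F(\lambda,z)=f(\lambda\zeta_k+ze_3)$ belongs to $H^\infty(\bD^2)$. With
$n=n_k$, we have
\[
\int_{\bT^2}F(\lambda,z)\,\bar\lambda^n\bigl(1+\re(\lambda^n\bar z)\bigr)\,dm(\lambda)\,dm(z)
=f_{[n]}(\zeta_k)+\tfrac12\partial_3f(0),
\]
because $\widehat F(2n,-1)=0$. The left side has modulus at most $\|f\|$, so
we can take $\psi(f)=\frac12\partial_3f(0)$.
\end{example}

\begin{example}
Let $d\geq2$. Renorm the Hardy space of $\bB_d$ by doubling the norm of the
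odd part of each function. The resulting space is unitarily invariant, with
$a_n=b_n$ for even $n$ and $a_n=b_n/4$ for odd $n$. Let $\cA$ be its
multiplier algebra. An even function has the same norm in $\cA$ as in
$H^\infty(\bB_d)$. So the functions $h_j$ constructed for $H^\infty(\bB_d)$
serve for $\cA$ too, and $\chi$ is singular.

Let $f^e$ and $f^o$ be the even and odd parts of $f\in\cA$. For $z\neq0$, let
$k^e$ and $k^o$ be the even and odd parts of the kernel function at $z$. They
are orthogonal, and $r=\|k^o\|/\|k^e\|\leq1/2$. Their span is invariant under
$M_f^*$. In the corresponding orthonormal basis, the restriction of $M_f^*$ is
the complex conjugate of
\[
\begin{pmatrix}f^e(z)&r^{-1}f^o(z)\\ rf^o(z)&f^e(z)\end{pmatrix}.
\]
The numerical range of this matrix contains the disk with center $f^e(z)$ and
radius $\frac12(r^{-1}-r)|f^o(z)|$. Hence
$|f^e(z)|+\frac34|f^o(z)|\leq\|f\|$. Since $n_k$ is even, integration over
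circles in $\bD\zeta_k$ gives
\[
|f_{[n_k]}(\zeta_k)|+\tfrac34|f_{[1]}(\zeta_k)|\leq\|f\|.
\]
So we can take $\psi(f)=\frac34f_{[1]}(\lim_k\zeta_k)$.
\end{example}

\section{Uniqueness of the predual}

A dual space $\cA$ has a \emph{strongly unique predual} if exactly one closed
subspace $E\subseteq\cA^*$ satisfies $E^*=\cA$ isometrically under the natural
pairing; see \cite{God89}. Given such an $E$, restriction to $E$ defines a
contractive projection $\Pi:\cA^{**}\to\cA$ with kernel $E^\perp$. To prove
that $E=\cA_*$, it suffices to show that $\Pi(K)=0$. Indeed, $K$ and $E^\perp$
are both complementary to $\cA$ in $\cA^{**}$, so the inclusion
$K\subseteq E^\perp$ forces equality.

The next lemma is contained in the work of Blecher and Magajna
\cite[Section 4]{BM05}. We include a short proof.

\begin{lem}\label{lem:module}
Let $\cA$ be a uniform algebra, and let $\Pi:\cA^{**}\to\cA$ be a contractive
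projection. Then $\Pi(fX)=f\,\Pi(X)$ for all $f\in\cA$ and $X\in\cA^{**}$.
\end{lem}

\begin{proof}
Write $\cA\subseteq C(Y)$, and let $y$ be a point of the Choquet boundary. The
functional $X\mapsto\Pi(X)(y)$ is unital and contractive, so it extends to a
state $\omega$ on $C(Y)^{**}$. The restriction of $\omega$ to $C(Y)$ is a
representing measure for $y$, and hence is the point mass at $y$. Thus
$\omega(|f-f(y)|^2)=0$, and the Cauchy-Schwarz inequality gives
$\omega(fX)=f(y)\omega(X)$. So $\Pi(fX)$ and $f\,\Pi(X)$ agree on the Choquet
boundary, and are therefore equal.
\end{proof}

Let $\Omega\subseteq\bC^d$ be a bounded domain. Recall that \emph{Gleason's
problem is solvable} at $a\in\Omega$ if every $f\in H^\infty(\Omega)$ with
$f(a)=0$ has the form $\sum_i(z_i-a_i)f_i$ with $f_i\in H^\infty(\Omega)$.

\begin{thm}\label{thm:gleason}
Let $\Omega\subseteq\bC^d$ be a bounded domain. Suppose that Gleason's problem
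is solvable at one point of $\Omega$, or that $\Omega$ is strictly
pseudoconvex with smooth boundary. Then $H^\infty(\Omega)$ has a strongly
unique predual.
\end{thm}

\begin{proof}
Let $\cA=H^\infty(\Omega)$. We first show that for some $a\in\Omega$,
\begin{equation}\label{eq:divide}
K=\sum_i(z_i-a_i)K.
\end{equation}
Suppose Gleason's problem is solvable at $a$. The map
$(f_i)\mapsto\sum_i(z_i-a_i)f_i$ has closed range $\ker\delta_a$, so the range
of its second adjoint is $\{X:X(\delta_a)=0\}$. This contains $K$. Thus any
$G\in K$ equals $\sum_i(z_i-a_i)X_i$ with $X_i\in\cA^{**}$. Since $q(G)=0$, we
may replace $X_i$ by $X_i-q(X_i)\in K$.

In the strictly pseudoconvex case, take any $a\in\Omega$, and choose
$\varphi\in C_c(\Omega)$ equal to $1$ near $a$. Then $\varphi K=0$, since
bounded weak-* null nets converge uniformly on compact sets. Also
$1-\varphi=\sum_i(z_i-a_i)\varphi_i$ with $\varphi_i\in C(\overline\Omega)$.
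So \eqref{eq:divide} follows from Proposition \ref{prop:spc}.

Now let $G\in K$ and $k\geq1$. Iterating \eqref{eq:divide}, we can write
$G=\sum_{|\alpha|=k}(z-a)^\alpha G_\alpha$ with $G_\alpha\in K$. By Lemma
\ref{lem:module},
\[
\Pi(G)=\sum_{|\alpha|=k}(z-a)^\alpha\,\Pi(G_\alpha).
\]
So $\Pi(G)$ vanishes to every order at $a$, and hence $\Pi(G)=0$.
\end{proof}

Gleason's problem is solvable at the center of a polydisk, by taking
successive differences, and at every point of a bounded planar domain. For the
ball, it was solved by Leibenson (see \cite[Section 6.6]{Rud80}). This proves
the second assertion of Theorem \ref{thm:predual}.

A general multiplier algebra is not a uniform algebra, so Lemma
\ref{lem:module} does not apply to it. We use instead a norming vector
argument, in the spirit of \cite{God89,DW11}.

\begin{proof}[Proof of the first assertion of Theorem \ref{thm:predual}]
Let $\cM$ be the multiplier algebra of a regular unitarily invariant space
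$\cH$. Suppose first that $\|f\|=\|f\|_e$ for every $f\in\cM$. Then the
multiplier norm of each polynomial is its supremum norm. Taking Fej\'er means
shows that $\cM=H^\infty(\bB_d)$ isometrically, and Theorem \ref{thm:gleason}
applies.

Otherwise, there is $f\in\cM$ with $\|f\|>\|f\|_e$. Then $M_f$ attains its
norm at a unit vector $x\in\cH$. Let $G\in K$ and $g=\Pi(G)$. For small $t>0$,
\eqref{eq:calkin} gives
\[
\|fx\pm tgx\|_\cH\leq\|f\pm tg\|\leq\|f\pm tG\|\leq\|f\|=\|fx\|_\cH.
\]
By the parallelogram law, $gx=0$. Since $g$ and $x$ are analytic and $x\neq0$,
we conclude that $g=0$. Hence $\Pi(K)=0$.
\end{proof}

\begin{rem}
We do not know whether $H^\infty(\Omega)$ has a unique predual for every
bounded domain $\Omega\subseteq\bC^d$. Theorem \ref{thm:gleason} shows that in
a counterexample, Gleason's problem must fail at every point.
\end{rem}

\begin{thebibliography}{GHX04}

\bibitem[AM00]{AM00} J. Agler and J. E. McCarthy, \emph{Complete
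Nevanlinna-Pick kernels}, J. Funct. Anal. 175 (2000), 111--124.

\bibitem[And78]{And78} T. Ando, \emph{On the predual of $H^\infty$}, Comment.
Math. Special Issue 1 (1978), 33--40.

\bibitem[AP00]{AP00} A. Arias and G. Popescu, \emph{Noncommutative
interpolation and Poisson transforms}, Israel J. Math. 115 (2000), 205--234.

\bibitem[BL04]{BL04} D. P. Blecher and C. Le Merdy, \emph{Operator algebras
and their modules}, Oxford University Press, 2004.

\bibitem[BM05]{BM05} D. P. Blecher and B. Magajna, \emph{Duality and operator
algebras: automatic weak* continuity and applications}, J. Funct. Anal. 224
(2005), 386--407.

\bibitem[CD16a]{CD16a} R. Clou\^atre and K. R. Davidson, \emph{Duality,
convexity and peak interpolation in the Drury-Arveson space}, Adv. Math. 295
(2016), 90--149.

\bibitem[CD16b]{CD16b} R. Clou\^atre and K. R. Davidson, \emph{The unit ball
of the predual of $H^\infty(\bB_d)$ has no extreme points}, Proc. Amer. Math.
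Soc. 144 (2016); arXiv:1504.01016.

\bibitem[CH22]{CH22} R. Clou\^atre and M. Hartz, \emph{Lebesgue decompositions
and the Gleason-Whitney property for operator algebras}, arXiv:2211.04366.

\bibitem[CG82]{CG82} B. J. Cole and T. W. Gamelin, \emph{Tight uniform
algebras and algebras of analytic functions}, J. Funct. Anal. 46 (1982),
158--220.

\bibitem[CR72]{CR72} B. J. Cole and R. M. Range, \emph{$A$-measures on complex
manifolds and some applications}, J. Funct. Anal. 11 (1972), 393--400.

\bibitem[DH23]{DH23} K. R. Davidson and M. Hartz, \emph{Interpolation and
duality in algebras of multipliers on the ball}, J. Eur. Math. Soc. 25 (2023);
arXiv:2003.14341.

\bibitem[DP98]{DP98} K. R. Davidson and D. R. Pitts, \emph{Nevanlinna-Pick
interpolation for non-commutative analytic Toeplitz algebras}, Integral
Equations Operator Theory 31 (1998), 321--337.

\bibitem[DW11]{DW11} K. R. Davidson and A. Wright, \emph{Operator algebras
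with unique preduals}, Canad. Math. Bull. 54 (2011), 411--421.

\bibitem[GHT23]{GHT23} E. Garc\'ia-S\'anchez, D. de Hevia and P. Tradacete,
\emph{Free objects in Banach space theory}, arXiv:2302.10807.

\bibitem[God89]{God89} G. Godefroy, \emph{Existence and uniqueness of
isometric preduals: a survey}, Contemp. Math. 85 (1989), 131--193.

\bibitem[GHX04]{GHX04} K. Guo, J. Hu and X. Xu, \emph{Toeplitz algebras,
subnormal tuples and rigidity on reproducing $\bC[z_1,\ldots,z_d]$-modules},
J. Funct. Anal. 210 (2004), 214--247.

\bibitem[KY14]{KY14} M. Kennedy and D. Yang, \emph{A non-self-adjoint Lebesgue
decomposition}, Anal. PDE 7 (2014), 497--512.

\bibitem[Ker71]{Ker71} N. Kerzman, \emph{H\"older and $L^p$ estimates for
solutions of $\bar\partial u=f$ in strongly pseudoconvex domains}, Comm. Pure
Appl. Math. 24 (1971), 301--379.

\bibitem[Pop95]{Pop95} G. Popescu, \emph{Multi-analytic operators on Fock
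spaces}, Math. Ann. 303 (1995), 31--46.

\bibitem[Rud80]{Rud80} W. Rudin, \emph{Function theory in the unit ball of
$\bC^n$}, Springer, 1980.

\bibitem[Tak58]{Tak58} M. Takesaki, \emph{On the conjugate space of operator
algebra}, T\^ohoku Math. J. 10 (1958), 194--203.

\bibitem[Ued09]{Ued09} Y. Ueda, \emph{On peak phenomena for non-commutative
$H^\infty$}, Math. Ann. 343 (2009), 421--429.

\end{thebibliography}

\end{document}
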